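\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\bx{\mathbf{x}}
\newcommand\bu{\boldsymbol{u}}
\newcommand\Ra{\mathrm{Ra}}
\newcommand\Nus{\mathrm{Nu}}
\newcommand\Pra{\mathrm{Pr}}
\newcommand\curl{\operatorname{\mathbf{curl}}}
\newcommand\rot{\operatorname{rot}}
\newcommand\dv{\operatorname{div}}
\newcommand\dn{\partial_{\mathbf n}}
\newcommand\cK{\mathcal K}
\newcommand\cM{\mathcal M}
\newcommand\cB{\mathcal B}
\newcommand\cL{\mathcal L}
\newcommand\cI{\mathcal I}

\begin{document}

\title{Steady convection rolls obeying the one-third law\\ for the Boussinesq equations}
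\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct steady solutions of the two dimensional Boussinesq system, in a layer heated from below, whose Nusselt number satisfies $\Nus=(c_*+o(1))\Ra^{1/3}$ as the Rayleigh number tends to infinity. The finite Prandtl number and the horizontal period are arbitrary, and the plates are stress-free or obey a Navier slip law. The constant $c_*>0$ is identified and does not depend on the Prandtl number. The proof is a fixed point argument in the stream-function and temperature variables, in which the skew-symmetry of the convective form selects the strength of the roll. For stress-free plates this justifies the leading order of the formal solution of Chini and Cox. It also shows that no upper bound for the heat transport in these models can have an exponent below $1/3$.
\end{abstract}

\noindent{\bf Key words}: Boussinesq equations, Rayleigh--B\'enard convection, stream-function form, Nusselt number, boundary layers.

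\smallskip\noindent{\bf Mathematics subject classifications (2020)}: 35Q35, 76R10, 76D10, 35B25.

\section{Introduction}

A fluid layer heated from below is the basic model for natural convection in the atmosphere, in planetary interiors and in many industrial devices. Its motion is governed by the Boussinesq system. The central question is how the Nusselt number $\Nus$, the ratio of the total heat flux to the conductive one, depends on the Rayleigh number $\Ra$. The classical answer of Malkus and Priestley \cite{Malkus,Priestley} is the law $\Nus\sim\Ra^{1/3}$.

Most rigorous work on this question concerns upper bounds. The estimate $\Nus\le C\Ra^{1/2}$ goes back to \cite{Howard,DC}. In two dimensions with stress-free plates, which is Rayleigh's original model, Whitehead and Doering \cite{WD} obtained the exponent $5/12$, and the recent preprint \cite{DJLW} reports the exponent $2/5$ for stress-free convection. Navier slip conditions are treated in \cite{DNN,BN}.

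Much less is known from below. The conductive state has $\Nus=1$ for every $\Ra$, so the problem is to decide whether \emph{some} solutions follow the classical law. Steady rolls are the natural candidates. For stress-free plates their formal boundary layer theory has a long history (see for instance \cite{Robinson}). It was completed by Chini and Cox \cite{CC}, whose matched expansion has an isothermal core of constant vorticity and gives $\Nus\sim\Ra^{1/3}$ with a prefactor independent of the Prandtl number. Computations up to $\Ra=10^{11}$ agree with this picture \cite{WGLCD}; see \cite{WGD} for no-slip plates. On the rigorous side, rolls have been obtained by bifurcation from the conductive state \cite{Yudovich,Rabinowitz}, but this does not bound their heat transport from below at large $\Ra$. The efficient flows of \cite{DT,Kumar} are designed without imposing the buoyancy-driven momentum equation, and the lower bound of \cite{FP26} concerns a stochastically forced system. We know of no earlier proof that the unforced system has solutions whose Nusselt number grows like any positive power of $\Ra$.

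Our starting point is the formulation used by Beir\~ao da Veiga, Mora and Silgado \cite{BMS} to analyze a virtual element scheme. They write the Boussinesq system in terms of the stream-function and the temperature. The convective form $\int\Delta\xi\,\curl\phi\cdot\nabla v$ of the momentum equation then vanishes for $v=\phi$, \emph{whatever the function $\xi$ is}. In \cite{BMS} this property leads to the existence and stability of discrete solutions. Here we freeze the advecting stream-function $\phi$ and keep the vorticity as the unknown. The resulting linear problem retains an exact energy balance, which determines the vorticity of the core without solving the viscous boundary layer. The same cancellation, with weights depending on $\phi$, shows that the core is homogeneous, as in the Prandtl--Batchelor theory \cite{Batchelor,FGLT}.

The main difficulty lies at the corners of the roll. Thermal layers in a fixed smooth cellular flow are well understood \cite{Childress,Soward,FP,NPR}. Our flow, however, is an unknown, and its limit is not Lipschitz at the corners, where it stagnates and secondary eddies could appear. We exclude such eddies by means of the logarithmic strain that the core induces at a corner, using an expansion of Kiselev--\v Sver\'ak type \cite{KS}. We then introduce nearly conformal streamline coordinates, a variant of the classical ones of Boussinesq and von Mises. In these coordinates both transport equations can be regarded as uniformly parabolic.

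The outcome is Theorem~\ref{th:main}. For every period, finite Prandtl number and finite friction coefficient, and for all large $\Ra$, there is a smooth steady roll with $\Nus=(c_*+o(1))\Ra^{1/3}$. The constant $c_*$ and the limiting flow are identified. No-slip plates are not covered.

Section~\ref{sec:prelim} sets up the problem and the limiting thermal layer. In Section~\ref{sec:adm} we introduce a convex set of admissible flows and construct the streamline coordinates. The linearized problem is estimated in Section~\ref{sec:lin}, and the main theorem is proved in Section~\ref{sec:main}. Section~\ref{sec:cons} draws a consequence and compares the result with earlier predictions.

\section{Preliminaries and the steady problem}\label{sec:prelim}

Let $a>0$ and $\Omega:=(0,a)\times(0,1)$, with points $\bx=(x,z)$ and center $\bx_0$. We denote by $\Gamma_D$ the union of the two horizontal sides, and by $H^1_D(\Omega)$ the space of functions in $H^1(\Omega)$ vanishing on $\Gamma_D$. The symbols $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2(\Omega)$. We set $\curl\phi:=(\partial_z\phi,-\partial_x\phi)$, $\rot\boldsymbol v:=\partial_xv_2-\partial_zv_1$ and $\T:=\R/\mathbb Z$. By odd reflection, the Dirichlet Laplacian on $\Omega$ satisfies the usual $W^{1,p}$ and $W^{2,p}$ estimates for $1<p<\infty$.

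\subsection{The steady Boussinesq system}

Given a Prandtl number $\Pra\in(0,\infty)$ and a friction coefficient $\gamma\in[0,\infty)$, we look for fields that are $2a$-periodic in $x$ and satisfy
\begin{equation}\label{RB}
\begin{aligned}
\Pra^{-1}(\bu\cdot\nabla)\bu-\Delta\bu+\nabla p&=\Ra\,\theta\,\boldsymbol e_2,\qquad \dv\bu=0 &&\text{in }\R\times(0,1),\\
\bu\cdot\nabla\theta-\Delta\theta&=0&&\text{in }\R\times(0,1),\\
u_2=0,\qquad \dn u_1+\gamma u_1&=0,\qquad \theta=\tfrac12-z&&\text{for }z\in\{0,1\}.
\end{aligned}
\end{equation}
Stress-free plates correspond to $\gamma=0$. We consider rolls, for which $u_1$ is odd in $x$ and $u_2,\theta$ are even. Their Nusselt number is $\Nus:=1+a^{-1}(u_2,\theta)$.

\subsection{The rescaled stream-function--temperature formulation}

We set
\[
\delta:=\Ra^{-1/3},\qquad \bu=\delta^{-2}\curl\phi,\qquad B(\phi;f,v):=\int_\Omega(\curl\phi\cdot\nabla f)\,v .
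\]
Let $\phi\in C^1(\overline\Omega)$ vanish on $\partial\Omega$, and let $H:\R\to\R$ be Lipschitz. Then $H(\phi)\curl\phi$ is the curl of a $C^1$ function vanishing on $\partial\Omega$, so it is orthogonal to gradients. This gives the skew-symmetry identities
\begin{equation}\label{skew}
B(\phi;f,H(\phi))=0,\qquad B(\phi;f,H(\phi)f)=0\qquad\forall f\in H^1(\Omega).
\end{equation}

Taking the rotation of the momentum equation, we arrive at the following problem: find $\phi\in W^{2,4}(\Omega)\cap H^1_0(\Omega)$, $\theta\in\frac12-z+H^1_D(\Omega)$ and $\zeta\in\gamma(2z-1)\partial_z\phi+H^1_0(\Omega)$ such that
\begin{align}
B(\phi;\theta,v)+\delta^2(\nabla\theta,\nabla v)&=0&&\forall v\in H^1_D(\Omega),\label{eqT}\\
\Pra^{-1}B(\phi;\zeta,v)+\delta^2(\nabla\zeta,\nabla v)&=-\delta(\theta,\partial_xv)&&\forall v\in H^1_0(\Omega),\label{eqV}\\
-\Delta\phi&=\zeta.\label{eqS}
\end{align}

A solution with $\zeta\in C^{1/2}(\overline\Omega)$ yields a smooth solution of \eqref{RB}. Indeed, extend $\phi,\zeta$ oddly and $\theta$ evenly in $x$, with period $2a$. The equations then hold weakly in the strip, and Schauder estimates applied in turn to \eqref{eqS}, \eqref{eqT} and \eqref{eqV} give smoothness up to the plates. There $\zeta=\gamma\dn\phi$ is the Navier condition. The pressure exists by \eqref{eqV}, and it is periodic because $\partial_xp$ is odd and periodic.

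Choosing $v=\theta-\frac12+z$ in \eqref{eqT}, we obtain
\begin{equation}\label{flux}
\delta^2\big(\|\nabla\theta\|^2-a\big)=-(\theta,\partial_x\phi).
\end{equation}
In particular, $\Nus=a^{-1}\|\nabla\theta\|^2$.

\subsection{The limit problem}

Let $\Psi\in H^1_0(\Omega)$ solve $-\Delta\Psi=1$, and define
\[
\beta:=\frac1a\int_0^a\partial_z\Psi(x,0)\,dx\in\Big(0,\frac12\Big),\qquad \cI:=\frac1a\int_{\Gamma_D}|\dn\Psi|^2 .
\]
The thermal layer will be described by the problem of Childress \cite{Childress}. We seek a function $\Theta$ on $\T\times[0,\infty)$, smooth except at the points $(t,0)$ with $t\in\{0,\beta,\frac12,\frac12+\beta\}$, such that $|\Theta|\le Ce^{-cy}$ for some $c,C>0$ and
\begin{equation}\label{limit}
\begin{gathered}
\partial_t\Theta=\partial_y^2\Theta,\qquad \Theta(t+\tfrac12,y)=-\Theta(t,y),\\
\Theta(t,0)=\tfrac12\quad(0<t<\beta),\qquad \partial_y\Theta(t,0)=0\quad(\beta<t<\tfrac12).
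\end{gathered}
\end{equation}

\begin{lemma}\label{lem:unique}
Problem \eqref{limit} has at most one solution.
\end{lemma}
\begin{proof}
Let $D$ be the difference of two solutions. Its derivatives decay exponentially in $y$, by interior estimates for the heat equation. The function $t\mapsto\int_0^\infty D^2\,dy$ is continuous on $\T$ by dominated convergence. Except at four points, its derivative is $-2\int_0^\infty|\partial_yD|^2dy$. Periodicity forces $\partial_yD=0$, and hence $D=0$.
\end{proof}

We will prove in Proposition~\ref{prop:flux} that the solution exists and that the number
\begin{equation}\label{defQ}
Q:=2\int_0^\infty\Theta(\tfrac12,y)\,dy,
\end{equation}
which depends only on $a$, is positive.

\section{Admissible stream-functions}\label{sec:adm}

In this section we define the set on which the fixed point argument takes place, and we study the streamlines of its elements.

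\subsection{The admissible set and notations}

We fix a number $m_*>0$, whose value will be chosen in Section~\ref{sec:main}. From now on $c,C>0$ depend only on $a,\Pra,\gamma,m_*$, and every statement is understood for $\delta$ small enough in terms of these quantities. We write $f\asymp g$ if $cg\le f\le Cg$. Let
\[
\Lambda:=\log(1/\delta),\qquad R:=\exp(\Lambda^{1/4}),\qquad N:=\lceil\Lambda^2\rceil,\qquad \lambda(s):=\min\{\Lambda,\log(e+1/s)\}.
\]
Thus $R$ grows faster than any power of $\Lambda$ and more slowly than any power of $1/\delta$. The function $\lambda\ge1$ is nonincreasing, $s\lambda(s)$ is increasing, and $\lambda(s^2)\le2\lambda(s)$.

Let $d=d(\bx)$ be the distance to $\partial\Omega$ and $r=r(\bx)$ the distance to the nearest corner. We have $d\le r$ and
\begin{equation}\label{area}
|\{rd<\delta R\}|\le C\delta R\Lambda .
\end{equation}
For $g\in C(\overline\Omega)$ we put $m(g):=g(\bx_0)$. We denote by $\cM$ the set of functions $g\in C(\overline\Omega)$ such that $g(2\bx_0-\bx)=g(\bx)$ and
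\begin{itemize}
\item[${\bf K1}$:] $|g|\le\Lambda^{2/3}$ in $\Omega$;
\item[${\bf K2}$:] $|g-m(g)|\le\delta$ where $rd\ge\delta R$;
\item[${\bf K3}$:] $|g|\le\Lambda^{-1/10}$ where $r\le\delta^{1/2}/R$;
\item[${\bf K4}$:] $g$ vanishes at the four corners, and $|g(\bx)-g(\bx')|\le\delta^{-4}|\bx-\bx'|^{1/2}$ in $\overline\Omega$.
\end{itemize}
The admissible set is
\[
\cK:=\{g\in\cM:\ m_*/2\le m(g)\le2m_*\}.
\]
Both sets are convex and compact in $C(\overline\Omega)$, and $\cK$ contains $m_*\min\{1,rd/\delta\}$. The notation $o(1)$ refers to $\delta\to0$ and is uniform with respect to $g\in\cK$.

\subsection{Behaviour near the boundary}

We begin with a version of the corner expansion in \cite{KS}. Let $r_0:=\frac12\min\{a,1\}$.

\begin{lemma}\label{lem:corner}
Let $g\in L^\infty(\Omega)$, and let $\phi\in H^1_0(\Omega)$ solve $-\Delta\phi=g$. If $\bx\in\overline\Omega$ and $0<r=|\bx|\le r_0/4$, then
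\[
|\nabla\phi(\bx)-s_g(r)\,(z,x)|\le Cr\|g\|_{L^\infty},\qquad
s_g(r):=\frac2\pi\int_r^{r_0}\!\!\int_0^{\pi/2}g(\rho\cos\vartheta,\rho\sin\vartheta)\sin2\vartheta\,d\vartheta\,\frac{d\rho}\rho .
\]
\end{lemma}
\begin{proof}
Extend $g$ and $\phi$ to the disc $\{|\xi|<r_0\}$, oddly in each variable. Let $\mathcal E(\xi):=-\frac1{2\pi}\log|\xi|$. The difference between $\phi$ and the potential $\int_{|\xi|<r_0}\mathcal E(\bx-\xi)g(\xi)\,d\xi$ is harmonic, odd in each variable and bounded by $C\|g\|_{L^\infty}$. Its gradient is therefore $O(r\|g\|_{L^\infty})$. The same bound holds for the contribution of $\{|\xi|<2r\}$ to the gradient of the potential. For $|\xi|\ge2r$ we write
\[
\nabla\mathcal E(\bx-\xi)=\nabla\mathcal E(-\xi)+D^2\mathcal E(\xi)\,\bx+O(r^2|\xi|^{-3}).
\]
The remainder contributes $O(r\|g\|_{L^\infty})$. By parity, the only other term with nonzero integral against $g$ comes from $\partial_1\partial_2\mathcal E=\xi_1\xi_2/(\pi|\xi|^4)$, and it equals $s_g(2r)(z,x)$. Finally, $|s_g(2r)-s_g(r)|\le C\|g\|_{L^\infty}$.
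\end{proof}

In the rest of the paper, $g\in\cK$, $m:=m(g)$, and $\phi\in H^1_0(\Omega)$ solves $-\Delta\phi=g$.

\begin{lemma}\label{lem:geom}
There exists $d_0\in(0,r_0/2)$, depending only on $a$, such that
\begin{gather}
\|\phi-m\Psi\|_{C^1(\overline\Omega)}\le\delta^{1/4},\label{C1}\\
c\,r\lambda(r)\le(\bx_0-\bx)\cdot\nabla\phi,\qquad|\nabla\phi|\le Cr\lambda(r)\qquad\text{where }d\le d_0,\label{grad}\\
c\,rd\le\phi\le C\Lambda\,rd\qquad\text{in }\Omega.\label{size}
\end{gather}
\end{lemma}
\begin{proof}
By ${\bf K1}$, ${\bf K2}$ and \eqref{area}, we have $\|g-m\|_{L^3}\le C\Lambda(\delta R)^{1/3}$. The $W^{2,3}$ estimate gives \eqref{C1}.

The function $\Psi$ satisfies \eqref{grad}, with $\log(e+1/r)$ in place of $\lambda(r)$, in some neighborhood $\{d\le d_0\}$ of the boundary. Near the corners this follows from Lemma~\ref{lem:corner}, since $s_1(r)=\frac2\pi\log(r_0/r)$. Away from them it follows from Hopf's lemma. Together with \eqref{C1}, this proves \eqref{grad} for $r\ge\delta^{1/8}$.

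Now let $r\le\delta^{1/8}$, so that $\lambda(r)\asymp\Lambda$. We consider the corner at the origin, the others being identical, and split the integral defining $s_g(r)$ into three ranges.
\begin{itemize}
\item For $\rho\ge\delta^{1/2}R$, condition ${\bf K2}$ applies outside a set of angles of measure $C/R$. The inner integral equals $m+o(1)$, so this range contributes an amount between $c\Lambda$ and $C\Lambda$.
\item By ${\bf K1}$, the range $\delta^{1/2}/R\le\rho\le\delta^{1/2}R$ contributes $O(\Lambda^{2/3}\log R)=O(\Lambda^{11/12})$.
\item For $\rho\le\delta^{1/2}/R$ we have $|g|\le\min\{\Lambda^{-1/10},\delta^{-4}\rho^{1/2}\}$. Splitting at $\rho=\delta^{10}$, we see that this range contributes $O(\Lambda^{9/10})$.
\end{itemize}
Hence $s_g(r)\asymp\Lambda$. The error in Lemma~\ref{lem:corner} is $O(r\Lambda^{2/3})$, and \eqref{grad} follows.

For $d\ge d_0$, estimate \eqref{size} is a consequence of \eqref{C1}. Otherwise, we integrate \eqref{grad} along the ray from $\bx_0$ through $\bx$, between $\bx$ and $\partial\Omega$. This segment lies in $\{d\le d_0\}$ and has length between $d(\bx)$ and $Cd(\bx)$. On it $r\le Cr(\bx)$, and $r\ge r(\bx)/2$ within distance $d(\bx)/2$ of $\bx$. This gives both bounds.
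\end{proof}

\subsection{Streamline coordinates and the transformed forms}

We define
\[
\ell:=\int_\Omega g=am+o(1),\qquad h:=\frac{\delta}{\sqrt\ell},\qquad y:=\frac{\phi}{\ell h}.
\]
Note that $h\asymp\delta$ and that $y$ is defined on all of $\overline\Omega$. We also set $\Sigma:=\T\times(0,2N)$, $\Sigma_n:=\T\times(n,n+1)$ and $\nabla_h:=(h\partial_t,\partial_y)$. Integrals over $\Sigma$ and $\Sigma_n$ are taken with respect to $dt\,dy$.

\begin{proposition}\label{prop:coord}
There exists a $C^1$ function $t:\{y\le2N\}\to\T$ with the following properties.
\begin{itemize}
\item[(a)] The map $(t,y)$ is a homeomorphism onto $\overline\Sigma$, and a $C^1$ diffeomorphism away from the corners. The symmetry $\bx\mapsto2\bx_0-\bx$ becomes $t\mapsto t+\frac12$, and the bottom side becomes $[0,\beta+o(1)]\times\{0\}$. For $0\le s\le2N$, the set $\{y\ge s\}$ is star-shaped about $\bx_0$.
\item[(b)] There are a symmetric matrix field $A=\mathrm{Id}+O(\Lambda^{-1/3})$ and a vector field $b$ on $\Sigma$ such that $d\bx\asymp h|b|^2\,dt\,dy$ and
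\begin{equation}\label{forms}
\begin{aligned}
(\curl\phi\cdot\nabla f)\,d\bx&=\ell h\;\partial_tf\,dt\,dy,\\
\delta^2\,\nabla f\cdot\nabla v\,d\bx&=\ell h\;A\nabla_hf\cdot\nabla_hv\,dt\,dy,\\
\delta\,\partial_xv\,d\bx&=\ell h\;b\cdot\nabla_hv\,dt\,dy.
\end{aligned}
\end{equation}
\item[(c)] Let $t_1,\dots,t_4$ be the values of $t$ at the corners, and $\varrho:=\min_i\operatorname{dist}_\T(t,t_i)+hy$. Then $\varrho\le Cr^2\lambda(r)$, while $\varrho\ge cr^2$ on $\partial\Omega$. Moreover,
\begin{equation}\label{bbound}
|b|^2\le\frac{C}{\varrho\,\lambda(\varrho)},\qquad\int_{\Sigma_n}|b|^2\le C\Lambda\quad(0\le n<2N).
\end{equation}
\end{itemize}
\end{proposition}
\begin{proof}
Extend $g$ by zero. With $\xi:=\bx-\bx_0$ and $\xi^\perp:=(-\xi_2,\xi_1)$, we define
\[
V(\bx):=\xi^\perp\int_1^\infty g(\bx_0+s\xi)\,s\,ds .
\]
This field is continuous on $\overline\Omega\setminus\{\bx_0\}$ and vanishes on $\partial\Omega$. In the sense of distributions, $\rot V=\int_1^\infty\partial_s\big(s^2g(\bx_0+s\xi)\big)ds=-g$ away from $\bx_0$. Hence $\curl\phi+V$ is irrotational in $\Omega\setminus\{\bx_0\}$, with circulation $\ell$ around $\bx_0$. It is the gradient of a $C^1$ function $\sigma$ with values in $\R/\ell\mathbb Z$, which we normalize by $\sigma(0,0)=0$. We set $t:=\sigma/\ell$ and $\Phi:=(\sigma,\phi)$.

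By \eqref{size}, the set $\{y\le2N\}$ is contained in $\{d\le\delta^{1/3}\}$. On the latter set $|V|\le C\Lambda^{2/3}d$. Considering separately $r\le\delta^{1/8}$ and $r\ge\delta^{1/8}$, we deduce from \eqref{grad} that $|V|\le C\Lambda^{-1/3}|\nabla\phi|$ there. Consequently, away from the corners,
\begin{equation}\label{conf}
D\Phi=|\nabla\phi|\,\big(\text{a rotation}+O(\Lambda^{-1/3})\big),\qquad j:=\det D\Phi=\curl\phi\cdot\nabla\sigma\asymp|\nabla\phi|^2 .
\end{equation}

By \eqref{grad} and \eqref{size}, each ray from $\bx_0$ meets the level set $\{y=s\}$, $0<s\le2N$, exactly once and transversally. This level set is thus a closed curve around $\bx_0$. Since $j>0$, the function $\sigma$ is strictly monotone along it, and it increases by $\ell$ in one turn. The same is true on $\partial\Omega$, where the derivative of $\sigma$ with respect to arclength is $|\nabla\phi|$. This gives the homeomorphism and the star-shapedness in (a). The remaining assertions in (a) follow from the symmetry of $g$ and from \eqref{C1}.

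We have $j\,d\bx=\ell^2h\,dt\,dy$ and $\delta^2=\ell h^2$. The chain rule gives \eqref{forms} with
\[
A:=j^{-1}D\Phi\,D\Phi^{T},\qquad b:=\sqrt\ell\,j^{-1}\partial_x\Phi .
\]
Then \eqref{conf} yields the estimate of $A$, and $|b|^2\asymp j^{-1}\asymp(r\lambda(r))^{-2}$. This proves (b).

The segment from $\bx$ to its nearest corner stays in $\{d\le\delta^{1/3}\}$. Integrating $D\Phi$ along it, we get $\varrho\le Cr^2\lambda(r)$. Integrating $|\nabla\phi|\ge cr$ along the boundary, we get $\varrho\ge cr^2$ on $\partial\Omega$. By the properties of $\lambda$,
\[
\varrho\lambda(\varrho)\le Cr^2\lambda(r)\lambda(r^2)\le C(r\lambda(r))^2,
\]
which is the first bound in \eqref{bbound}. The second follows by integrating $C/\varrho$.
\end{proof}

\section{The linearized problem and its estimates}\label{sec:lin}

Given $g\in\cK$ and its stream-function $\phi$, we now let $\theta$ and $\zeta$ be the solutions of \eqref{eqT} and \eqref{eqV}, without imposing \eqref{eqS}. They exist and are unique by \eqref{skew} and the Lax--Milgram lemma. By uniqueness, $\theta$ is odd and $\zeta$ is even under $\bx\mapsto2\bx_0-\bx$.

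We write $\zeta=\zeta_1+\zeta_2$. Here $\zeta_1\in H^1_0(\Omega)$ solves \eqref{eqV}, and $\zeta_2$ solves the homogeneous equation with the boundary values of $\zeta_b:=\gamma(2z-1)\partial_z\phi$. The weak maximum principle and \eqref{C1} give
\begin{equation}\label{maxp}
|\theta|\le\tfrac12,\qquad|\zeta_2|\le C .
\end{equation}
Our goal is to compute the heat flux and to prove that $\zeta\in\cM$.

\subsection{Preliminary results}

Each of the functions $\theta,\zeta_1,\zeta_2$ is a solution $f\in H^1(\Omega)$ of an equation of the form
\begin{equation}\label{model}
\mu B(\phi;f,v)+\delta^2(\nabla f,\nabla v)=-\delta(k,\partial_xv)\qquad\forall v\in H^1_0(\Omega),
\end{equation}
with $\mu\in\{1,\Pra^{-1}\}$ and $k\in\{0,\theta\}$. For such a solution we set
\[
E_n(f):=h\int_{\{y>n\}}|\nabla f|^2\,d\bx,\qquad S_n(k):=h^{-1}\int_{\{y>n\}}k^2\,d\bx .
\]
The first lemma combines \eqref{skew} with Widman's hole-filling device \cite{Widman}.

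\begin{lemma}\label{lem:decay}
Let $f$ satisfy \eqref{model}, and let $0\le n<2N$ be an integer. There are a constant $f_n$ and a number $\kappa\in(0,1)$, the latter independent of $n$, $g$ and $\delta$, such that
\begin{align}
E_{n+1}(f)&\le C\inf_{s\in\R}\|f-s\|^2_{L^2(\Sigma_n)}+CS_n(k),\label{cacc}\\
\|f-f_n\|^2_{L^2(\Sigma_n)}&\le C\big(E_n(f)-E_{n+1}(f)+S_n(k)\big),\label{poinc}\\
E_{n+1}(f)&\le\kappa E_n(f)+S_n(k).\label{hole}
\end{align}
If $f(t+\frac12,y)=-f(t,y)$, one can take $f_n=0$.
\end{lemma}
\begin{proof}
Let $\eta:=\min\{1,(y-n)_+\}$ and take $v=\eta^2(f-s)$ in \eqref{model}. Since $\eta$ is a function of $\phi$, the convective term vanishes by \eqref{skew}. The Young inequality gives
\[
\|\eta\nabla f\|^2\le C\|(f-s)\nabla\eta\|^2+C\delta^{-2}\int_{\{y>n\}}k^2\,d\bx .
\]
Multiplying by $h$ and using \eqref{forms}, we obtain \eqref{cacc}.

Next, let $w\in C_c^\infty(n,n+1)$ be a translate of a fixed function with integral one. Put $\bar f(t):=\int f(t,y)w(y)\,dy$ and $f_n:=\int_\T\bar f$. Testing \eqref{model} with $\chi(t)w(y)$, where $\chi\in H^1(\T)$, we get
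\[
\Big|\int_\T\bar f\,\chi'\,dt\Big|\le C\big(\|\nabla_hf\|_{L^2(\Sigma_n)}+\|kb\|_{L^2(\Sigma_n)}\big)\|\chi\|_{H^1(\T)} .
\]
We choose $\chi$ with zero mean and $\chi'=\bar f-f_n$, and obtain a bound for $\|\bar f-f_n\|_{L^2(\T)}$. In addition, $\|f-\bar f\|_{L^2(\Sigma_n)}\le C\|\partial_yf\|_{L^2(\Sigma_n)}$. By Proposition~\ref{prop:coord}(b), these two estimates give \eqref{poinc}.

It follows that $E_{n+1}\le C(E_n-E_{n+1}+S_n)$, which is \eqref{hole} with $\kappa=C/(C+1)$.
\end{proof}

For pointwise estimates we will use parabolic theory. We write $P=(\tau,X,y)\in\R\times\R^2$ and $|P|_*:=|\tau|^{1/2}+|(X,y)|$, and we denote by $\cB_\rho(P)$ the balls of this metric. They have measure $C\rho^4$. In these variables $\nabla$ and $\dv$ act on $(X,y)$. We recall the following results of Moser \cite{Moser}, Giaquinta and Struwe \cite{GS}, and Aronson \cite{Aronson}.

\begin{proposition}\label{prop:parab}
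Let $\cL:=\mu\partial_\tau-\dv(\widehat A\nabla)$, where $\mu>0$ and $\widehat A$ is a measurable symmetric matrix with eigenvalues in $[\frac12,2]$. There exist $\alpha\in(0,1)$, $q>2$ and $C$, depending only on $\mu$, with the following properties.
\begin{itemize}
\item[(i)] Every weak solution $U$ of $\cL U=0$, or of the adjoint equation, in $\cB_\rho$ satisfies
\[
\sup_{\cB_{\rho/2}}|U|+\rho^\alpha\sup_{P,P'\in\cB_{\rho/2}}\frac{|U(P)-U(P')|}{|P-P'|_*^\alpha}+\rho^{1-4/q}\|\nabla U\|_{L^q(\cB_{\rho/2})}\le C\rho^{-2}\|U\|_{L^2(\cB_\rho)} .
\]
\item[(ii)] The fundamental solution satisfies $|G(P,P')|\le C|P-P'|_*^{-2}$. Off the diagonal it solves the equation in $P$ and the adjoint equation in $P'$. If $F$ is bounded and has bounded support, the energy solution of $\cL U=\dv F$ that vanishes for large negative $\tau$ is $U(P)=-\int\nabla'G(P,P')\cdot F(P')\,dP'$.
\end{itemize}
\end{proposition}

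We fix $\alpha$ and $q$ valid for both values of $\mu$. To a function $f$ on $\Sigma$ we associate
\[
\widehat f(\tau,X,y):=f(\tau+hX,y).
\]
Then $\partial_\tau\widehat f=\widehat{\partial_tf}$ and $\nabla\widehat f=\widehat{\nabla_hf}$. Therefore \eqref{forms} turns \eqref{model} into
\begin{equation}\label{lift}
\cL\widehat f=\dv(\widehat k\,\widehat b),\qquad\dv\widehat b=0\qquad\text{in }\{0<y<2N\}.
\end{equation}
The second identity holds because $\int_\Omega\partial_xv=0$ for $v\in H^1_0(\Omega)$. The point of this lifting is that $\cL$ is parabolic uniformly in $\delta$.

We extend $\widehat A$ by the identity to $y\ge2N$. We extend it to $y<0$ by $\widehat A(P^*):=J\widehat A(P)J$, where $P^*:=(\tau,X,-y)$ and $J:=\operatorname{diag}(1,-1)$. Then solutions of $\cL U=0$ that vanish on $\{y=0\}$ can be reflected oddly.

\subsection{Estimates for the temperature}

\begin{lemma}\label{lem:theta}
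We have $|\theta|\le Ce^{-c\min\{y,2N\}}$ in $\Omega$, and $S_n(\theta)\le C\Lambda e^{-cn}$ for $0\le n\le2N$.
\end{lemma}
\begin{proof}
From \eqref{maxp} and \eqref{cacc} we get $E_1(\theta)\le C$. Then \eqref{hole} and \eqref{poinc}, with $f_n=0$, give $\|\theta\|_{L^2(\Sigma_n)}\le Ce^{-cn}$. Proposition~\ref{prop:parab}(i), applied to $\widehat\theta$ in unit balls, yields the pointwise bound for $1\le y\le2N-1$. For $y\le1$ it follows from \eqref{maxp}, and in $\{y\ge2N-1\}$ from the maximum principle.

By Proposition~\ref{prop:coord}, each band $\{n<y<n+1\}$ with $n<2N$ has area at most $Ch\Lambda$. We sum over the bands and add the contribution of $\{y>2N\}$. Since $N\ge\Lambda^2$, the factor $h^{-1}$ in the latter is absorbed by decreasing $c$.
\end{proof}

\begin{proposition}\label{prop:flux}
Problem \eqref{limit} has a solution, the number $Q$ in \eqref{defQ} is positive, and
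\[
h\|\nabla\theta\|^2=Q+o(1).
\]
\end{proposition}
\begin{proof}
Fix $\chi\in C^\infty(\T)$ with $\chi(t+\frac12)=-\chi(t)$ and $\chi=\frac12$ in a neighborhood of $[0,\beta]$. Let $\eta(y):=(1-y/N)_+$ and $\xi:=\chi(t)\eta(y)$, extended by zero. By Proposition~\ref{prop:coord}(a), $\theta-\xi\in H^1_D(\Omega)$. Using it in \eqref{eqT}, together with \eqref{skew} and \eqref{forms}, we obtain
\[
E_0(\theta)=-\int_\Sigma\theta\,\chi'\eta+\int_\Sigma A\nabla_h\theta\cdot\nabla_h\xi .
\]
The first integral is bounded by Lemma~\ref{lem:theta}, and $\|\nabla_h\xi\|_{L^2(\Sigma)}^2\le C(N^{-1}+h^2N)=o(1)$. Hence
\begin{equation}\label{E0}
E_0(\theta)\le C,\qquad h\|\nabla\theta\|^2=E_0(\theta)=-\int_\Sigma\theta\,\chi'\eta+o(1).
\end{equation}

Take any sequence $\delta\to0$, with arbitrary choices of $g\in\cK$. Along a subsequence, $\theta$ converges weakly in $L^2(\T;H^1(0,M))$, for every $M$, to a function $\Theta$. This function inherits the antisymmetry and the bound $Ce^{-cy}$, and its trace equals $\frac12$ on $(0,\beta)$.

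Let $v\in C_c^\infty(\T\times[0,\infty))$ vanish near the arcs $[0,\beta]$ and $[\frac12,\frac12+\beta]$ of $\{y=0\}$. It is admissible in \eqref{eqT} for small $\delta$, and $A\nabla_hv\to(0,\partial_yv)$ uniformly. Therefore
\[
\iint\big(-\Theta\,\partial_tv+\partial_y\Theta\,\partial_yv\big)\,dt\,dy=0 .
\]
So $\Theta$ solves the heat equation for $y>0$. The odd extension of $\Theta-\frac12$ solves it for $0<t<\beta$, and the even extension of $\Theta$ solves it for $\beta<t<\frac12$. Thus $\Theta$ has the required smoothness and is the solution of \eqref{limit}.

By the Neumann condition, $\int_0^\infty\Theta\,dy$ equals $Q/2$ on $[\beta,\frac12]$ and $-Q/2$ on $[\frac12+\beta,1]$. The function $\chi$ changes by $-1$ over the first interval and by $1$ over the second, and it is constant on the remaining two. Hence the right-hand side of \eqref{E0} tends to $Q$. By Lemma~\ref{lem:unique} this limit does not depend on the sequence, so the convergence is uniform on $\cK$. Finally, lower semicontinuity gives $Q\ge\iint|\partial_y\Theta|^2>0$.
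\end{proof}

\subsection{Estimates for the vorticity}

We first show that the vorticity is almost constant outside the layer.

\begin{lemma}\label{lem:core}
The function $\zeta$ satisfies ${\bf K4}$, and $|\zeta-\zeta(\bx_0)|\le\delta$ in $\{y\ge N+1\}$. Moreover,
\begin{equation}\label{slices}
\sup_{0<y<2N}\|\zeta_1(\cdot,y)\|_{L^2(\T)}\le C\Lambda^{1/2}.
\end{equation}
\end{lemma}
\begin{proof}
Testing the equation of $\zeta_1$ with $\zeta_1$ gives $\delta\|\nabla\zeta_1\|\le\|\theta\|$. Thus $E_0(\zeta_1)\le CS_0(\theta)\le C\Lambda$. Also $E_1(\zeta_2)\le C$, by \eqref{maxp} and \eqref{cacc}. Iterating \eqref{hole} and using Lemma~\ref{lem:theta}, we get
\begin{equation}\label{Ezeta}
E_n(\zeta_1)+E_n(\zeta_2)\le C\Lambda e^{-cn}\qquad(1\le n\le2N).
\end{equation}
Since $\zeta_1(\cdot,0)=0$, the left-hand side of \eqref{slices} is at most $C\sum_{n<2N}E_n(\zeta_1)^{1/2}\le C\Lambda^{1/2}$.

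By \eqref{C1} and \eqref{E0}, we have $\delta^2\|\Delta\zeta_1\|\le C\|\nabla\zeta_1\|+\delta\|\nabla\theta\|\le C/\delta$. Hence $\|\zeta_1\|_{H^2}\le C\delta^{-3}$. For $\zeta_2$ we use
\[
\Delta(\zeta_2-\zeta_b)=\dv\big(\Pra^{-1}\delta^{-2}\zeta_2\curl\phi-\nabla\zeta_b\big),\qquad\|\zeta_b\|_{W^{1,4}}\le C\Lambda,
\]
which gives $\|\zeta_2\|_{W^{1,4}}\le C\delta^{-2}$. So $\|\zeta\|_{C^{1/2}}\le C\delta^{-3}$. At the corners $\nabla\phi=0$, and therefore $\zeta=0$. This proves ${\bf K4}$.

By \eqref{Ezeta} and $N\ge\Lambda^2$, we have $\|\nabla\zeta\|_{L^2(\{y>N\})}\le\delta^{50}$. Let $\widetilde\zeta$ be the average of $\zeta$ over discs of radius $\delta^{12}$. Since $|\nabla y|\le C/\delta$, the discs centered in $\{y\ge N+1\}$ lie in $\{y>N\}$. On $\{y\ge N+1\}$ we thus have $|\zeta-\widetilde\zeta|\le\delta^2$ and $|\nabla\widetilde\zeta|\le C\delta^{38}$. This set is star-shaped about $\bx_0$, so $|\zeta-\zeta(\bx_0)|\le\delta$ on it.
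\end{proof}

The next lemma is the main estimate inside the layer. The singularity $\varrho^{-1/2}$ of $b$ is critical for the parabolic scaling, and the smallness comes from the extra factor $\lambda^{-1/2}$ in \eqref{bbound}.

\begin{lemma}\label{lem:point}
Let $t_0\in\T$, $0<y_0\le N+1$ and $y_1:=\min\{1,y_0\}$. Then
\[
|\zeta_1(t_0,y_0)|\le C\lambda(y_1)^{-1/2}+C\Lambda^{1/2}y_1^\alpha .
\]
\end{lemma}
\begin{proof}
Let $P_0:=(t_0,0,y_0)$ and $\cB^+_\rho:=\cB_\rho(P_0)\cap\{y>0\}$, and take $\mu=\Pra^{-1}$. We define
\[
F:=\big(\widehat\theta-\widehat\theta(P_0)\big)\,\widehat b\ \text{ in }\cB_4^+,\qquad F:=0\ \text{ elsewhere}.
\]
Let $U_1$ be the energy solution of $\cL U_1=\dv F$ in $\{y>0\}$ that vanishes on $\{y=0\}$ and for large negative $\tau$. Put $U_2:=\widehat\zeta_1-U_1$.

\paragraph{Step 1: The homogeneous part.}
By \eqref{lift}, $\cL U_2=0$ in $\cB_4^+$, and $U_2=0$ on $\{y=0\}$. The energy estimate and \eqref{bbound} give $\|U_1\|_{L^2(\cB_4^+)}\le C\|F\|_{L^2}\le C\Lambda^{1/2}$. By \eqref{slices}, the same bound holds for $\widehat\zeta_1$. If $y_0\ge1$, we apply Proposition~\ref{prop:parab}(i) in $\cB_1(P_0)$. If $y_0<1$, we apply it to the odd extension of $U_2$ in $\cB_3((t_0,0,0))$. In both cases
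\[
|U_2(P_0)|\le C\Lambda^{1/2}y_1^\alpha .
\]

\paragraph{Step 2: The Green function.}
Let $K(P'):=G(P_0,P')-G(P_0^*,P')$. By reflection and Proposition~\ref{prop:parab}(ii),
\begin{equation}\label{repr}
U_1(P_0)=-\int_{\{y'>0\}}\nabla K\cdot F\,dP'.
\end{equation}
Here $F\in L^2$ need not be bounded, but it is bounded near $P_0$. The formula follows by truncating $F$ and passing to the limit, using the energy estimate and Proposition~\ref{prop:parab}(i).

Let $\mathcal A_\rho:=\cB_{2\rho}^+\setminus\cB_\rho^+$. The points within distance $\rho/2$ of $\mathcal A_\rho$ are at distance at least $\rho/2$ from both $P_0$ and $P_0^*$. At these points $K$ solves the adjoint equation and $|K|\le C\rho^{-2}$. If $\rho\ge32y_0$, the H\"older estimate for $G(\cdot,P')$ in $\cB_{\rho/4}(P_0)$ improves this bound to $C\rho^{-2}(y_0/\rho)^\alpha$. Covering $\mathcal A_\rho$ by boundedly many balls of radius $\rho/4$, we conclude that
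\begin{equation}\label{Kq}
\|\nabla K\|_{L^q(\mathcal A_\rho)}\le C\rho^{4/q-3}\min\{1,y_1/\rho\}^\alpha\qquad(0<\rho\le2).
\end{equation}

\paragraph{Step 3: The source.}
The function $\widehat\theta$ is bounded and solves a homogeneous equation in $\cB_{y_1}(P_0)$. Hence $|\widehat\theta-\widehat\theta(P_0)|\le C\min\{1,\rho/y_1\}^\alpha$ on $\mathcal A_\rho$.

Let $p<2$ be the conjugate exponent of $q$. For fixed $(X,y)$, the variable $\tau$ ranges in $\cB_{2\rho}^+$ over an interval of length at most $8\rho^2$. By \eqref{bbound} and the monotonicity of $s\lambda(s)$ and of $\lambda$,
\[
\int_{\cB_{2\rho}^+}|\widehat b|^p\le C\rho^2\int_0^{\rho^2}\frac{ds}{(s\lambda(s))^{p/2}}\le C\rho^{4-p}\lambda(\rho)^{-p/2}\qquad(0<\rho\le2).
\]
We insert these bounds and \eqref{Kq} in \eqref{repr}. The H\"older inequality yields
\[
|U_1(P_0)|\le C\sum_{\rho\in\{2,1,\frac12,\dots\}}\min\Big\{\frac{\rho}{y_1},\frac{y_1}{\rho}\Big\}^\alpha\lambda(\rho)^{-1/2}.
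\]
For $\rho\le y_1^{1/2}$ we have $\lambda(\rho)\ge\lambda(y_1)/2$, so these terms add up to at most $C\lambda(y_1)^{-1/2}$. The others add up to at most $Cy_1^{\alpha/2}\le C\lambda(y_1)^{-1/2}$. Together with Step 1, this gives the result.
\end{proof}

\begin{proposition}\label{prop:M}
For every $g\in\cK$, the vorticity $\zeta$ belongs to $\cM$.
\end{proposition}
\begin{proof}
The symmetry and ${\bf K4}$ have already been established. If $rd\ge\delta R$, then \eqref{size} gives $y\ge cR\ge N+1$, so ${\bf K2}$ follows from Lemma~\ref{lem:core}. By \eqref{maxp} and Lemma~\ref{lem:point}, $|\zeta|\le C\Lambda^{1/2}$ for $y\le N+1$. Lemma~\ref{lem:core} extends this bound to $\Omega$, which proves ${\bf K1}$.

To verify ${\bf K3}$, consider a point of $\Omega$ with $r\le\delta^{1/2}/R$, and let $(t_0,y_0)$ be its coordinates. Put $\rho:=1/R$. By \eqref{size} and Proposition~\ref{prop:coord}(c),
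\[
y_0\le C\Lambda\rho^2<\rho/2,\qquad\min_i\operatorname{dist}_\T(t_0,t_i)\le C\delta\Lambda .
\]
In particular $\lambda(y_0)\ge\Lambda^{1/4}$, and Lemma~\ref{lem:point} gives $|\zeta_1(t_0,y_0)|\le C\Lambda^{-1/8}$.

For $\zeta_2$ we work in the half cylinder $\{|\tau-t_0|<\rho^2,\ X^2+y^2<\rho^2,\ y>0\}$. Its flat side $\{y=0\}$ corresponds to points of $\partial\Omega$ with $\varrho\le2\rho^2$, and hence with $r\le C\rho$. By \eqref{grad}, $|\widehat\zeta_2|\le\varepsilon:=C\Lambda\rho$ on that side. Let $U$ solve $\cL U=0$ in the half cylinder, with the values $(|\widehat\zeta_2|-\varepsilon)_+$ on the parabolic boundary. The maximum principle gives $0\le U\le C$ and $|\widehat\zeta_2|\le\varepsilon+U$. Since $U$ vanishes on the flat side, odd reflection and Proposition~\ref{prop:parab}(i) yield
\[
|\zeta_2(t_0,y_0)|\le\varepsilon+C(y_0/\rho)^\alpha\le C(\Lambda/R)^\alpha .
\]
Thus $|\zeta(t_0,y_0)|\le C\Lambda^{-1/8}\le\Lambda^{-1/10}$, as required.
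\end{proof}

\section{Existence and asymptotic analysis}\label{sec:main}

The constant $Q$ depends only on $a$, so we may now choose $m_*$. We set
\begin{equation}\label{consts}
m_*:=\Big(\frac{Q^2}{a(1+\gamma\cI)^2}\Big)^{1/3},\qquad c_*:=\Big(\frac{Q^4}{a^2(1+\gamma\cI)}\Big)^{1/3}.
\end{equation}

\begin{theorem}\label{th:main}
Let $a>0$, $\Pra\in(0,\infty)$ and $\gamma\in[0,\infty)$. There exists $\Ra_0=\Ra_0(a,\Pra,\gamma)$ such that, for every $\Ra\ge\Ra_0$, system \eqref{RB} has a smooth $2a$-periodic roll solution whose stream-function is positive in $\Omega$. As $\Ra\to\infty$, these solutions satisfy
\[
\Nus=\big(c_*+o(1)\big)\,\Ra^{1/3},\qquad\Ra^{-2/3}\bu\to m_*\curl\Psi\quad\text{uniformly in }\overline\Omega .
\]
Moreover, $\Ra^{-2/3}\rot\bu\to m_*$ and $\theta\to0$ uniformly on compact subsets of $\Omega$.
\end{theorem}
\begin{proof}
We first compute the core value of the linearized vorticity, then find a fixed point, and finally pass to the limit.

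\paragraph{Step 1: The energy balance.}
Let $g\in\cK$, and let $\phi,\theta,\zeta$ be as in Section~\ref{sec:lin}. We take $v=\phi$ in \eqref{eqV}. Although $\zeta$ is not the vorticity of $\phi$, the convective term vanishes by \eqref{skew}. Using \eqref{flux}, Proposition~\ref{prop:flux} and $\delta/h=\sqrt\ell$, we obtain
\[
(\nabla\zeta,\nabla\phi)=\delta\big(\|\nabla\theta\|^2-a\big)=Q\sqrt{am}+o(1).
\]
On the other hand, Green's formula and the boundary values of $\zeta$ give
\[
(\nabla\zeta,\nabla\phi)=(\zeta,g)+\gamma\int_{\Gamma_D}|\dn\phi|^2=a\,m\,m(\zeta)+a\gamma\cI\,m^2+o(1).
\]
In the last equality we used \eqref{area}, \eqref{C1} and the fact that both $g$ and $\zeta$ satisfy ${\bf K1}$ and ${\bf K2}$. Comparing the two expressions and recalling \eqref{consts}, we find
\begin{equation}\label{ampl}
\frac{m(\zeta)+\gamma\cI\,m}{1+\gamma\cI}=\frac{Q}{(1+\gamma\cI)\sqrt{am}}+o(1)=m_*\Big(\frac{m_*}{m}\Big)^{1/2}+o(1).
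\end{equation}

\paragraph{Step 2: The fixed point.}
For $g\in\cK$ we define
\[
\mathcal Tg:=\frac{\zeta+\gamma\cI\,g}{1+\gamma\cI}.
\]
Proposition~\ref{prop:M} and the convexity of $\cM$ show that $\mathcal Tg\in\cM$. The value $m(\mathcal Tg)$ is the left-hand side of \eqref{ampl}. It lies within $o(1)$ of the interval $[m_*/\sqrt2,\sqrt2\,m_*]$, so $\mathcal T$ maps $\cK$ into itself for small $\delta$.

Fix such a $\delta$, and let $g_k\to g$ uniformly in $\cK$. Then $\phi_k\to\phi$ in $W^{2,4}(\Omega)$, and hence in $C^1(\overline\Omega)$. By the coercivity of \eqref{eqT} and \eqref{eqV}, we have $\theta_k\to\theta$ and $\zeta_k\to\zeta$ in $H^1(\Omega)$. Since $\cM$ is compact, $\zeta_k\to\zeta$ uniformly. Thus $\mathcal T$ is continuous, and Schauder's theorem provides a fixed point $g\in\cK$.

At the fixed point $\zeta=g=-\Delta\phi$, so \eqref{eqT}--\eqref{eqS} hold with $\zeta\in C^{1/2}(\overline\Omega)$. As explained in Section~\ref{sec:prelim}, this gives a smooth solution of \eqref{RB}. Its stream-function is positive by \eqref{size}.

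\paragraph{Step 3: The limit.}
At the fixed point, \eqref{ampl} reads $m=m_*(m_*/m)^{1/2}+o(1)$. Hence $m\to m_*$. By Proposition~\ref{prop:flux},
\[
\Ra^{-1/3}\,\Nus=\frac\delta a\|\nabla\theta\|^2=\frac{\sqrt\ell}{a}\big(Q+o(1)\big)\longrightarrow Q\Big(\frac{m_*}a\Big)^{1/2}=c_* .
\]
The remaining limits follow from \eqref{C1}, ${\bf K2}$ and Lemma~\ref{lem:theta}.
\end{proof}

\begin{remark}
The Prandtl number multiplies only the convective term of \eqref{eqV}, and this term drops out in Step 1. This is why $m_*$ and $c_*$ are independent of $\Pra$, although the equation for the vorticity in the layer is not.
\end{remark}

\section{Consequences and comparison with earlier predictions}\label{sec:cons}

A steady planar roll is also a solution of the time dependent system, in two or three dimensions. Theorem~\ref{th:main} therefore limits what any a priori bound can achieve.

\begin{corollary}
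Fix $a$, $\Pra$ and $\gamma$ as in Theorem~\ref{th:main}. Let $\Nus_{\max}(\Ra)$ be the supremum of the long-time averaged Nusselt number over all horizontally periodic solutions of the time dependent Boussinesq system with these wall conditions and period $2a$ in $x$, in dimension two or three. Then
\[
\liminf_{\Ra\to\infty}\Ra^{-1/3}\,\Nus_{\max}(\Ra)\ge c_*>0 .
\]
\end{corollary}

For $\gamma=0$, the theorem confirms the features predicted in \cite{CC} and observed in \cite{WGLCD}: an isothermal core of constant vorticity, velocities of order $\Ra^{2/3}$, and a one-third law whose prefactor depends only on the aspect ratio.

For the square roll, $a=1$, symmetry gives $\beta=\frac14$. In this case Soward \cite{Soward} solved \eqref{limit} by the Wiener--Hopf method. In our normalization his value, which plays no role in the proofs above, reads
\[
Q=\frac1{\sqrt\pi}\sum_{n=0}^\infty\frac{(-1)^n}{\sqrt{2n+1}}\approx0.3767,\qquad\text{so that}\qquad c_*=Q^{4/3}\approx0.272\quad\text{for }\gamma=0 .
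\]
By \eqref{consts}, wall friction leaves the exponent unchanged and multiplies the prefactor by $(1+\gamma\cI)^{-1/3}$.

\begin{remark}
The proof gives no usable value of $\Ra_0$, and it is not uniform in $\Pra$ or $\gamma$. In particular it does not treat no-slip plates or infinite Prandtl number. We do not claim that the rolls are unique or dynamically stable. Whether other solutions transport heat faster than $\Ra^{1/3}$ is not decided here.
\end{remark}

\end{document}
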